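\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sv}{\operatorname{sv}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\CCv}{\operatorname{CC}_{\mathrm{val}}}
\newcommand{\CCc}{\operatorname{CC}_{\mathrm{cen}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\tilde O}

\title{Communication Complexity of Euclidean $k$-Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

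\begin{document}
\maketitle

\begin{abstract}
Distributed and streamed data are usually clustered through a summary that preserves the cost of every center set. Lower bounds for such summaries do not apply to algorithms that only have to solve the clustering problem, and that may interact or reread the input. We determine how many bits such algorithms need for Euclidean $k$-means when $k$ and the dimension $d$ are large. With $s$ sites, estimating the optimal cost within a factor $1\pm\eps$ takes $\tilde\Theta(sk+k/\eps^3)$ bits, and finding $(1+\eps)$-approximate centers takes $\tilde\Theta(sk+kd\min\{s,1/\eps\}+k/\eps^3)$ bits. The upper bounds hold for all parameters. The lower bounds allow any number of rounds and assume $d=\Omega(\eps^{-2}\log k)$. They are tight up to logarithmic factors when $k\ge 2^{\log^2(1/\eps)}$, and they give the exponent $3-O(1/a)$ when $k\ge\eps^{-a}$. Matching bounds for multi-pass streaming follow. The main step embeds set disjointness on about $k/\eps^3$ elements into a single $k$-means optimum, using PCPs of proximity and a Euclidean embedding of the short code.
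\end{abstract}

\section{Introduction}

In the Euclidean $k$-means problem we are given a multiset $P\subseteq\R^d$, and we look for a set $C$ of $k$ centers that minimizes $\cost(P,C):=\sum_{p\in P}\dist^2(p,C)$. We write $\OPT$ for the minimum.

When $P$ is spread over many machines or arrives as a stream, the standard approach is to compress it into a coreset, a small weighted set that preserves $\cost(P,C)$ for every $C$ \cite{HM04}. The optimal number of points in a coreset is now known up to logarithmic factors \cite{CLSS22,CLSSS22,HLW24,HHLX26}. Zhu, Tian, Huang and Huang \cite{ZTHH24} asked for the number of \emph{bits}. They proved that any data structure preserving all costs needs $\Omega(kd/\eps^2)$ bits in high dimension, and they applied their compression scheme to distributed and streaming clustering.

In those applications, preserving all costs is a means to an end. What one wants is a good solution, or its cost. Moreover, machines can exchange several rounds of messages, and a stream can often be read again. An algorithm could first locate the promising solutions and then spend its bits on them alone, and a lower bound for data structures does not constrain it. This raises the question: how many bits does it take to \emph{solve} $k$-means? For $s$ sites the best published protocol sends $\tO(sk+kd/\eps^4)$ bits \cite{CWWZ26}, while the lower bound $\Omega(sk)$ of \cite{CSWZ16} does not depend on $\eps$.

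We show that, for large $k$, the price of accuracy is $k/\eps^3$. Our main contribution is the lower bound. It holds for two parties who may interact freely and only have to output one number.

\subsection{Problem Definition and Our Results}

As in \cite{ZTHH24}, input points lie in the grid $[\Delta]^d$. Logarithms are to base 2, and $\tO(\cdot)$ hides factors polylogarithmic in $n,\Delta,s,k,d,1/\eps$.

\begin{definition}[Communication complexity of $k$-means]
There are $s\ge2$ sites holding multisets of points of $[\Delta]^d$, whose union $P$ has at most $n$ points. Each site has a private two-way channel to a coordinator, who has no input. Coins are public, and neither the number of rounds nor local computation is restricted. We define $\CCv$ as the least worst-case number of bits with which the coordinator can output a number in $(1\pm\eps)\OPT$ with probability at least $2/3$. We define $\CCc$ in the same way for outputting $k$ centers of cost at most $(1+\eps)\OPT$.
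\end{definition}

Table~\ref{tab} summarizes the bounds.

\begin{table}[h]
\centering
\caption{Our results. The lower bounds are shown for $d=\Omega(\eps^{-2}\log k)$ and $k\ge2^{\log^2(1/\eps)}$.}\label{tab}
\smallskip
\begin{tabular}{|c|c|c|}
\hline
 & Optimal cost & Centers\\\hline
Previous upper bound \cite{CWWZ26} & $\tO(sk+kd/\eps^4)$ & $\tO(sk+kd/\eps^4)$\\\hline
Upper bound & $\tO(sk+k/\eps^3)$ & $\tO(sk+kd\min\{s,1/\eps\}+k/\eps^3)$\\\hline
Lower bound & $\tilde\Omega(sk+k/\eps^3)$ & $\tilde\Omega(sk+kd\min\{s,1/\eps\}+k/\eps^3)$\\\hline
\end{tabular}
\end{table}

\noindent\textbf{Communication upper bounds.} Our protocols do not build a coreset.

\begin{theorem}[Communication upper bounds]\label{thm:upper}
For all values of the parameters,
\[
\CCv\le\tO\Big(sk+\frac{k}{\eps^3}\Big),\qquad
\CCc\le\tO\Big(sk+kd\min\Big\{s,\frac1\eps\Big\}+\frac{k}{\eps^3}\Big).
\]
\end{theorem}

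The proof is in Section~\ref{sec:upper}. For $d\ge\eps^{-2}$ the terms that involve $\eps$ are below the bound $kd/\eps^2$ of \cite{ZTHH24} by a factor of at least $1/\eps$.

\medskip
\noindent\textbf{Communication lower bounds.} Every term in Theorem~\ref{thm:upper} is necessary.

\begin{theorem}[Communication lower bounds]\label{thm:lower}
There is an absolute constant $c_0$ with the following property. Let $k\ge c_0$, $\eps\le1/c_0$, $d\ge c_0\eps^{-2}\log k$ and $n,\Delta\ge(skd/\eps)^{c_0}$, and put
\[
\Lambda:=\frac{k}{\eps^3}\cdot\Big(2^{\log^2(1/\eps)/\log k}\,\log k\Big)^{-c_0}.
\]
Then
\[
\CCv\ge\Omega\Big(\frac{sk}{\log k}+\Lambda\Big),\qquad
\CCc\ge\Omega\Big(\frac{sk}{\log k}+kd\min\Big\{s,\frac1\eps\Big\}+\Lambda\Big).
\]
\end{theorem}

The proof is in Section~\ref{sec:lower}. If $k\ge2^{\log^2(1/\eps)}$, then $\Lambda=\tilde\Omega(k/\eps^3)$ and both theorems are tight. If $k\ge\eps^{-a}$, then $\Lambda=\tilde\Omega(k/\eps^{3-c_0/a})$. In particular, no two-party protocol achieves $\tO(k/\eps^{3-\delta})$ for a constant $\delta>0$, even when $k$ is restricted to be polynomial in $1/\eps$. We know of no earlier lower bound for approximating the optimal cost whose dependence on $1/\eps$ is more than quadratic. When $d\min\{s,1/\eps\}\ge\eps^{-3}$, the bound for centers is tight for every $k\ge c_0$. For small $k$ we do not determine $\CCv$.

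\medskip
\noindent\textbf{Application: Multi-pass streaming.} Three passes and $\tO(kd+k/\eps^3)$ bits of memory suffice to find $(1+\eps)$-approximate centers. In the range of Table~\ref{tab}, no algorithm with polylogarithmically many passes can use substantially less (Corollary~\ref{cor:stream}).

\subsection{Technical Overview}

The upper bound is the product of two quantities. A near-optimal solution lies in a family of $\exp(\tO(k/\eps))$ candidates. The cost of one fixed candidate can be estimated from $\tO(\eps^{-2})$ bits, by sending many points at low precision and few points at high precision. We now describe the lower bound, in which about $k/\eps$ points each carry about $\eps^{-2}$ bits. We ignore lower-order factors.

\medskip
\noindent\textbf{Lemma~\ref{lem:disj}: From disjointness to column selection.} The players share a table with $N\approx k/\eps$ rows and $M\approx\eps^{-2}$ columns. Each column encodes an instance of set disjointness of size about $N$. A fixed CNF formula, obtained from a PCP of proximity, can be satisfied near a column only if the sets in that column intersect. Deciding whether some column has this property takes about $MN$ bits.

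\medskip
\noindent\textbf{Lemma~\ref{lem:embed}: From column selection to cost.} We hold each center in place with a heavy point, called an anchor. The displacement of a center from its anchor stores $m\approx1/\eps$ Boolean variables, and further points reward satisfied clauses. A row of the table is stored in the inner products of a point with $M$ \emph{selector} anchors. These inner products are $\pm\eps$, so they fit in a vector of small norm.

No player may know the relevant column, since he could announce it. The choice has to be made by the optimization. We therefore place the rows in groups, and put each group at equal distance from its $M$ selectors. A center moves toward the points it serves, so a group gains most when all of it uses one selector. This selects a column.

\medskip
\noindent\textbf{Lemma~\ref{lem:geo}: Sharing the selectors.} There are about $k$ groups and only $k$ centers, so each selector must be adjacent to about $M$ groups. The selectors of one group must point in $M$ independent directions. In addition, no location may be closer to many groups than their selectors are, since moving a center there would gain more than the whole signal. The even and odd vertices of the $M$-dimensional hypercube have these properties, but there are $2^M$ of them. We use matrices over $\F_q$ under rank-one updates instead. This is the degree-two short code \cite{BGHMRS15,BKS19}. It has size $M^{O(\log M/\log q)}$ and loses a factor $\poly(q)$, which explains the form of $\Lambda$.

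\subsection{Other Related Work}

\noindent\textbf{Distributed and streaming clustering.} Coreset-based protocols appear in \cite{BEL13,ZTHH24,CWWZ26}. Our first step, finding a rough solution after projecting to low dimension, follows \cite{GMMMO03,CWWZ26}. In one pass, a coreset can be maintained in $\tO(kd/\eps^4)$ words \cite{WWXZ26}. Dexter et al.\ \cite{DDWY23} prove streaming lower bounds for $k$-means, including $\tilde\Omega(kd/\eps)$ for outputting centers. Our bound $kd\min\{s,1/\eps\}$ is an interactive bound of the kind known for distributed mean estimation \cite{ZDJW13}.

\medskip
\noindent\textbf{Summaries for optimization.} Prabhu, Schwiegelshohn and Shyam \cite{PSS26} show that $\tO(k/\eps^3)$ \emph{points} preserve approximation guarantees. They take a union bound over centers that are averages of $O(1/\eps)$ points \cite{IKI94}. Our candidate family is a variant of theirs. Our estimator is a multilevel Monte Carlo estimator \cite{Gil08}.

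\medskip
\noindent\textbf{Lower bound techniques.} Letting one center interact with many clusters is the key idea in the coreset lower bound of Huang, Li and Wu \cite{HLW24}. There the centers are chosen by the adversary, whereas ours must be optimal. PCP ideas were combined with two-party problems in \cite{ARW17}. Running-time lower bounds for approximating $k$-means are studied in \cite{CKSS26}.

\section{Preliminaries}

We write $x=y\pm z$ for $|x-y|\le z$. A multiset $T$ with mean $\mu$ satisfies
\begin{equation}\label{eq:mean}
\sum_{p\in T}\|p-c\|^2=\sum_{p\in T}\|p-\mu\|^2+|T|\,\|c-\mu\|^2,\qquad
\sum_{p\in T}\|p-\mu\|^2=\frac1{2|T|}\sum_{p,p'\in T}\|p-p'\|^2 .
\end{equation}
Hence a map that preserves all squared distances in $P$ within $1\pm\eps$ preserves the cost of every partition of $P$, and $\OPT$, within $1\pm\eps$. We use the following known results.

\begin{lemma}[Johnson--Lindenstrauss maps \cite{CW09}]\label{lem:jl}
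Let $\eta,\delta\in(0,1/2]$. Let $J$ be a suitably scaled sign matrix with $\Theta(\eta^{-2}\log(1/\delta))$ rows and $\Theta(\log(1/\delta))$-wise independent entries. For fixed $x,x'$, with probability at least $1-\delta$ we have $\ip{Jx}{Jx'}=\ip{x}{x'}\pm\eta\|x\|\|x'\|$.
\end{lemma}

\begin{lemma}[Set disjointness \cite{KS92,Raz92,BEOPV13}]\label{lem:dj}
Deciding with probability $0.6$ whether two subsets of $[U]$ intersect takes $\Omega(U)$ bits. Deciding whether the sets of $s=\Omega(\log U)$ sites have a common element takes $\Omega(sU)$ bits in the coordinator model.
\end{lemma}

\begin{lemma}[Good codes \cite{Spi96}]\label{lem:code}
There is $\delta_0>0$ such that, for every large $\ell$, some systematic binary code of length $\ell$ has dimension $\lfloor\delta_0\ell\rfloor$, distance at least $\delta_0\ell$, and an encoding circuit of size $O(\ell)$.
\end{lemma}

\begin{lemma}[Quasilinear PCPs of proximity \cite{BS08,Din07}]\label{lem:pcp}
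For every $\delta>0$ there are constants $D$ and $c'$ with the following property. For every circuit of large size $S$ with $n_0\le S$ inputs, there is a CNF formula of width at most $3$ on at most $S\log^{c'}S$ variables, including the inputs, in which each variable occurs in at most $D$ clauses, and such that:
\begin{itemize}
\item every accepted input extends to a satisfying assignment;
\item if an assignment violates fewer than $n_0/\log^{c'}S$ clauses, then its input part is within Hamming distance $\delta n_0$ of an accepted input.
\end{itemize}
\end{lemma}

The cited papers state soundness as a fraction of violated constraints and do not bound occurrences. To get the form above, write the constraints in CNF and repeat them until there are at least $n_0$ clauses. Then give each occurrence its own copy of the variable, and tie the variable and its copies by equalities along an expander \cite{PY91}. An assignment violating $t$ clauses can then be made consistent by $O(t)$ changes.

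\section{Proof of Theorem~\ref{thm:upper}: Communication Upper Bounds}\label{sec:upper}

We first give a protocol with $\tO(sk+kd/\eps+k/\eps^3)$ bits. It finds reference points, builds a family of candidate solutions, and estimates the cost of each candidate. It suffices to achieve accuracy $O(\eps)$ for small $\eps$.

\begin{lemma}[Reference points]\label{lem:ref}
With $\tO(sk+kd)$ bits and probability $0.99$, the parties can reach the following state. The coordinator knows a set $A$ of at most $k$ input points. The owner of each $p$ knows the index of a point $a(p)\in A$ and a number $r_p\ge\|p-a(p)\|$. The sum $R:=\sum_pr_p^2$ is $O(\OPT)$. The coordinator knows each site's share of $R$, and $n_a:=|\{p:a(p)=a\}|$ for each $a\in A$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:jl} to get a public map $\Pi$ into $O(\log n)$ dimensions that multiplies each squared distance in $P$ by a factor in $[1,2]$. Each site picks the best $k$ centers among its own projected points, and sends them with their cluster sizes. The coordinator picks the best $k$ centers among these weighted points. It broadcasts them and fetches their preimages $A$. Each site assigns $p$ to the $a\in A$ with $\Pi a$ nearest to $\Pi p$, sets $r_p=\|\Pi p-\Pi a(p)\|$, and reports its counts and its share of $R$.

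By \eqref{eq:mean}, restricting centers to data points at most doubles the optimum. So the local solutions cost at most $2\,\OPT(\Pi P)$ in total, and the weighted set has optimum at most $6\,\OPT(\Pi P)$. Thus $R\le2(2+12)\OPT(\Pi P)\le56\,\OPT$.
\end{proof}

If $R=0$, then $A$ is an exact solution, so assume $R>0$. A \emph{sample} is a point $p$ drawn with probability $r_p^2/R$. The coordinator requests one by choosing a site in proportion to its share.

\begin{lemma}[Candidates]\label{lem:cand}
From $A$ and $O(k/\eps)$ samples, the coordinator can build a family $\mathcal W$ of center sets with $\log|\mathcal W|=\tO(k/\eps)$ that contains a solution of cost $(1+O(\eps))\OPT$ with probability $0.9$.
\end{lemma}

\begin{proof}
Let $h=\lceil1/\eps\rceil$, and let $p_1,\dots,p_{kh}$ be the samples. A candidate is specified by a labeling of the samples with labels in $[k]$, by sizes $n_1,\dots,n_k\in[n]$, and by points $a_{j,1},\dots,a_{j,h}\in A$ for each $j$. Its $j$-th center is
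\[
c_j=\frac1h\sum_{l=1}^ha_{j,l}+\frac{R}{kh\,n_j}\sum_{t:\ p_t\text{ has label }j}\frac{p_t-a(p_t)}{r_{p_t}^2}.
\]
There are at most $k^{2kh}n^k$ candidates.

Fix an optimal partition into nonempty clusters $P_j$ with means $\mu_j$. Label the samples by their clusters, and let $n_j=|P_j|$. Let $\bar a_j$ be the mean of $a(p)$ over $p\in P_j$. Drawing the $a_{j,l}$ at random from these points shows that some choice has
\[
n_j\Big\|\frac1h\sum_la_{j,l}-\bar a_j\Big\|^2\le\frac1h\sum_{p\in P_j}\|a(p)-\mu_j\|^2\le2\eps\sum_{p\in P_j}\big(r_p^2+\|p-\mu_j\|^2\big).
\]
The second term of $c_j$ has mean $\mu_j-\bar a_j$. Its expected squared deviation is at most
\[
\frac{1}{kh\,n_j^2}\sum_{p\in P_j,\ r_p>0}\frac{r_p^2}{R}\cdot\frac{R^2\|p-a(p)\|^2}{r_p^4}\le\frac{R}{kh\,n_j}.
\]
So $\E\sum_jn_j\|c_j-\mu_j\|^2=O(\eps\,\OPT)$. Markov's inequality and \eqref{eq:mean} finish the proof.
\end{proof}

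\begin{lemma}[Estimating one cost]\label{lem:est}
The sites can send $\tO(\eps^{-2})$ random bits, generated without reference to $C$, such that for each fixed set $C$ of $k$ centers the coordinator can compute $(1\pm O(\eps))\cost(P,C)$ with probability $0.9$.
\end{lemma}

\begin{proof}
Let $L=\lceil\log(1/\eps)\rceil$. A \emph{view} of $p$ of level $\ell\in[L]$ is a vector $Jp$, where $J$ is a fresh matrix from Lemma~\ref{lem:jl} with $\eta=2^{-\ell}$ and $\delta=(\eps/k)^{O(1)}$. It takes $\tO(4^\ell)$ bits. With $a=a(p)$, the coordinator computes from it
\[
g_\ell(p)=\min_{c\in C}\Big(\|a-c\|^2+2\ip{J(p-a)}{J(a-c)}+\|J(p-a)\|^2\Big).
\]
The view of level $0$ is empty, and $g_0(p)=\dist^2(a,C)$. With probability $1-O(k\delta)$, the bracket equals $\|p-c\|^2\pm2^{-\ell}r_p(2\|p-c\|+3r_p)$ for all $c\in C$. For $\ell=0$ the same bound always holds for $\|a-c\|^2$. Writing $\delta_p=\dist(p,C)$ and taking the minimum gives
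\begin{equation}\label{eq:view}
g_\ell(p)=\delta_p^2\pm4\cdot2^{-\ell}r_p(\delta_p+r_p).
\end{equation}

A \emph{probe} of level $\ell\in[L]$ draws a sample $p$, and sends the index of $a(p)$, the number $r_p^2$, and views of levels $\ell-1$ and $\ell$. Its value is $R\,(g_\ell(p)-g_{\ell-1}(p))/r_p^2$. We use $t_\ell=\lceil L4^{-\ell}\eps^{-2}\rceil$ independent probes of level $\ell$, which take $\sum_\ell t_\ell\,\tO(4^\ell)=\tO(\eps^{-2})$ bits. The estimate is $\sum_an_a\dist^2(a,C)$ plus the sum over $\ell$ of the average value at level $\ell$.

For the analysis, replace $g_\ell(p)$ by $\delta_p^2$ whenever \eqref{eq:view} fails. This changes the estimate with probability at most $0.01$. The expectation now telescopes to $\sum_p\E g_L(p)$. Since $R=O(\OPT)$, we have $\sum_p(\delta_p+r_p)^2=O(\cost(P,C))$, so the bias is $O(\eps\cost(P,C))$. A probe of level $\ell$ has second moment at most $144\cdot4^{-\ell}R\sum_p(\delta_p+r_p)^2=O(4^{-\ell}\cost(P,C)^2)$. So the variance of the estimate is $O(\eps^2\cost(P,C)^2)$, and Chebyshev's inequality applies.
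\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run Lemma~\ref{lem:ref}, and fetch the samples of Lemma~\ref{lem:cand} in full. Then run $O(\log|\mathcal W|)$ independent copies of Lemma~\ref{lem:est} and take medians. With probability $0.99$ every candidate is estimated within $1\pm O(\eps)$. The candidate with the smallest estimate, together with this estimate, solves both problems. The total is $\tO(sk+kd/\eps+k/\eps^3)$ bits, which proves the bound on $\CCc$ for $s\ge1/\eps$.

Next, let the sites first apply a public map from Lemma~\ref{lem:jl} into $d'=O(\eps^{-2}\log n)$ dimensions. It preserves the cost of every partition within $1\pm\eps$. The protocol now takes $\tO(sk+k/\eps^3)$ bits, which proves the bound on $\CCv$.

If $s<1/\eps$, the coordinator also broadcasts the $d'$-dimensional centers, with $\tO(1)$ bits per coordinate. This costs $\tO(skd')\le\tO(k/\eps^3)$ bits. The centers define a near-optimal partition of $P$. Each site returns the number and the sum of its original points in each part, using $\tO(skd)$ bits in total, and the coordinator outputs the means.
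\end{proof}

\section{Proof of Theorem~\ref{thm:lower}: Communication Lower Bounds}\label{sec:lower}

The terms $sk/\log k$ and $kd\min\{s,1/\eps\}$ are proved in Section~\ref{sec:other}. The term $\Lambda$ uses two sites, Alice and Bob, and goes through the following problem. Throughout this section $k$ is sufficiently large.

\begin{definition}[Column selection]
There are $N=Gm$ Boolean variables, split into $G$ \emph{groups} of size $m$, and $b(x)$ denotes the group of $x$. We are given a CNF formula $\Psi$ of width at most $3$, in which each variable occurs in at most $D=O(1)$ clauses. We are also given a table $Y$ with a row for each variable and $M$ columns. A fixed set of $n_0$ rows has entries in $\{\pm1\}$, and the other rows are zero. The \emph{defect} of an assignment $u\in\{\pm1\}^N$ and a choice of columns $\mathbf i=(i_b)_{b\in[G]}$ is
\[
\dfc(u,\mathbf i):=\#\{\text{clauses violated by }u\}+\#\{x:\ u_x=-Y_{x,i_{b(x)}}\}.
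\]
The instance is \emph{perfect} if $\dfc(u,\mathbf i)=0$ for some $u$ and some constant $\mathbf i$. A random table is \emph{masked} if each nonzero row is uniform in $\{\pm1\}^M$ and different groups are independent.
\end{definition}

\subsection{Proof of Theorem~\ref{thm:lower}}

Our parameters are determined by a prime $q$ and an integer $\nu\ge2$ with $q^{\nu^2}\le\sqrt k$. Let $G\in[k/8,k/4]$ be a multiple of $q^{\nu^2}$, and let
\[
M=\frac{q^\nu-1}{q-1},\qquad m=4\Big\lfloor\frac{\sqrt M}4\Big\rfloor,\qquad
\zeta=\frac1{\lceil\log k\rceil^{c_1}},\qquad\lambda=\frac{\zeta}{q\lceil\log k\rceil^2},\qquad\kappa=\frac m{\lambda^9},
\]
where $c_1$ is a large integer constant. We will ensure that $m\ge\lambda^{-4}$. Then $m^2\le M\le4m^2$, $N\le k^2$ and $\kappa\le\poly(k)$. Note also that $\lambda q$ and $\lambda/\zeta$ tend to $0$ as $k$ grows.

\begin{lemma}[Disjointness to column selection]\label{lem:disj}
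There are a fixed formula $\Psi$ and a fixed split of the groups between Alice and Bob with the following property. From an instance of disjointness on $\lceil\zeta MN\rceil$ elements, the players can generate their rows of a masked table without communication. If the sets intersect, the instance is perfect. Otherwise every defect is at least $\zeta N$.
\end{lemma}

\begin{lemma}[Column selection to cost]\label{lem:embed}
A column selection instance defines a multiset $P$ and a number $V$. The size, dimension and norms of $P$ are at most $\poly(k)$. Each point of $P$ depends on at most one row of $Y$, and $V$ is a sum of terms that each depend on at most one row. If the table is masked, then with probability $0.99$ we have $\OPT=O(N)$ and
\[
\kappa(\OPT-V)\ \ge\ 4\lambda\min_{u,\mathbf i}\dfc(u,\mathbf i)-O(\lambda^2N),
\]
and, if the instance is perfect, also $\kappa(\OPT-V)\le O(\lambda^2N)$.
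\end{lemma}

These lemmas are proved in Sections~\ref{sec:disj} and~\ref{sec:embed}.

\begin{proof}[Proof of Theorem~\ref{thm:lower} (the term $\Lambda$)]
Let $E=\log(1/\eps)$, and choose a prime $q$ with $0<\log q-8E^2/\log k\le2$. We show that $\CCv=\Omega(\lambda^{51}k/\eps^3)$, which is $\Omega(\Lambda)$ for large $c_0$. If $\eps>\lambda^{17}$, this follows from the two-site bound $\Omega(k)$ in Section~\ref{sec:other}. So assume $\eps\le\lambda^{17}$.

Let $\nu$ be the largest integer with $q^{\nu/2}\le\lambda^{12}/\eps$. Then $\nu\ge2$ and $\nu^2\log q\le4E^2/\log q\le\frac12\log k$. From $q^{\nu-1}\le M\le q^\nu$ we get
\[
\lambda^{-4}\le\lambda^{13}/\eps\le m\le\lambda^{12}/\eps .
\]
In particular $1/\eps\le\poly(k)$.

Given an instance of disjointness, the players apply Lemmas~\ref{lem:disj} and~\ref{lem:embed}. Alice also takes the points that depend on no row. They learn $V$ to precision $1/\poly(k)$ with $O(\log k)$ bits. Since $\lambda\ll\zeta$, the thresholds for $\OPT-V$ in the two cases are at least $\lambda^2N/\kappa=\lambda^{11}N/m$ apart. On the other hand, $\eps\,\OPT=O(\lambda^{12}N/m)$. So a $(1\pm O(\eps))$-approximation of $\OPT$ decides the instance.

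To obtain a legal input, round the points to a lattice of spacing $1/\poly(k)$. This changes $\OPT$ negligibly, because $\sqrt{\OPT}$ moves by at most $\sqrt{|P|}$ times the largest displacement. Then apply a public sign matrix with $d_0=O(\eps^{-2}\log k)$ rows. With probability $0.99$ it preserves $\OPT$ within $1\pm\eps$, up to a known scale. After scaling and shifting, the points lie in $[\poly(k)]^{d_0}$, and we pad them with constant coordinates. The reduction succeeds with probability above $0.6$. By Lemma~\ref{lem:dj},
\[
\CCv\ge\Omega(\zeta MN)\ge\Omega(\lambda m^3G)\ge\Omega(\lambda^{40}k/\eps^3).
\]

Finally, suppose that the coordinator has near-optimal centers for such an input. It projects them onto the bounding box of the grid, rounds them, and sends them to the two sites, which return their costs. This takes $O(kd_0\log k)$ bits. Since $\CCc=\Omega(kd)$ by Section~\ref{sec:other}, the bound for $\CCv$ holds for $\CCc$ up to a factor $O(\log k)$, which is absorbed by $c_0$.
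\end{proof}

\subsection{Proof of Lemma~\ref{lem:disj}: Disjointness to Column Selection}\label{sec:disj}

Let $G_0$ be the largest even integer below $G/\log^{c_2}k$, where $c_2$ is a large constant. We call $G_0$ of the groups \emph{input groups}, give half of them to each player, and put $n_0=G_0m$. All other rows are zero. By Lemma~\ref{lem:code}, take two codes with symbols $\pm1$. The code $\mathrm{Id}$ encodes elements of $[M]$ and has length $m/4$. The code $\mathrm{Enc}$ encodes subsets of $[N_0]$, where $N_0=\Omega(n_0)$, and has length $n_0/8$.

For $i\in[M]$ and $X,X'\subseteq[N_0]$, we define a word $w(i,X,X')$ with one block of length $m/2$ for each input group. Each block starts with $\mathrm{Id}(i)$. The second halves of Alice's blocks together form $\mathrm{Enc}(X)$, and those of Bob's blocks form $\mathrm{Enc}(X')$. For $u\in\{\pm1\}^{n_0}$, let $u^\times\in\{\pm1\}^{n_0/2}$ list the products $u_1u_2,u_3u_4,\dots$.

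Consider the circuit that accepts $u$ if $u^\times=w(i,X,X')$ for some $i$ and some intersecting $X,X'$. It reads $i,X,X'$ from the systematic positions, re-encodes and compares, so it has size $O(n_0)$. Let $\Psi$ be the formula from Lemma~\ref{lem:pcp} with $\delta=\delta_0^2/40$. For large $c_2$, its auxiliary variables fit into the remaining groups.

For large $c_1$ we have $MN_0\ge\lceil\zeta MN\rceil$. So the players can view their sets as $M$ pairs $X_i,X_i'\subseteq[N_0]$. Independently for each $i$, they choose the input part of column $i$ uniformly among the strings $u$ with $u^\times=w(i,X_i,X_i')$. Each player can do this for his or her own groups. Every single entry is uniform and the columns are independent, so the table is masked.

If $X_i$ and $X'_i$ intersect, then column $i$ extends to a satisfying assignment, and the instance is perfect.

Conversely, suppose $\dfc(u,\mathbf i)<\zeta N$. For large $c_1$, Lemma~\ref{lem:pcp} shows that the input part of $u$ is within distance $\delta n_0$ of an accepted string. It is also within distance $\delta n_0$ of the string $\tilde u=(Y_{x,i_{b(x)}})_x$. Hence $\tilde u^\times$ is within distance $2\delta n_0$ of some $w(i,X,X')$ with $X\cap X'\ne\emptyset$. Each input group with $i_b\ne i$ contributes at least $\delta_0m/4$ to this distance, so there are at most $8\delta G_0/\delta_0$ such groups. The other groups carry pieces of $\mathrm{Enc}(X_i)$ and $\mathrm{Enc}(X_i')$. Therefore $\mathrm{Enc}(X_i)$ and $\mathrm{Enc}(X)$ differ in at most $2\delta n_0+2\delta n_0/\delta_0<\delta_0n_0/8$ positions. This forces $X=X_i$, and likewise $X'=X_i'$. So the sets intersect. \qed

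\subsection{Construction of the Selectors}

\begin{lemma}[Geometry of the short code]\label{lem:geo}
There are a number $\theta\in[1/(2q),1/2]$, unit vectors $B_b$ for $b\in[G]$, at most $G$ subsets of $[G]$ called \emph{cells}, and a vector $F_f$ with $\|F_f\|^2=\theta$ for each cell $f$, such that:
\begin{enumerate}
\item For $b\ne b'$ we have $0\le\ip{B_b}{B_{b'}}\le\theta$, and the value is $\theta$ if $b$ and $b'$ share a cell. For each $b$ we have $\sum_{b'}\ip{B_b}{B_{b'}}\le G/M$.
\item $\ip{B_b}{F_f}=\theta$ if $b\in f$. If $b\notin f$, then $\ip{B_b}{F_f}\le\theta-\frac1{2q}$. If $f\ne f'$, then $\ip{F_f}{F_{f'}}\le\theta-\frac1{2q}$.
\item Each $b$ lies in exactly $M$ cells, and the Gram matrix of their vectors has all eigenvalues at least $\frac1{2q}$. These cells can be listed as $f_b(1),\dots,f_b(M)$ so that, for each $i$, the map $b\mapsto f_b(i)$ is at most $q$-to-one.
\end{enumerate}
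\end{lemma}

\begin{proof}
It suffices to treat $G=q^{\nu^2}$, since we can take copies in orthogonal subspaces. Identify the groups with the matrices $b\in\F_q^{\nu\times\nu}$. Let $H$ contain one nonzero vector from each one-dimensional subspace of $\F_q^\nu$, so that $|H|=M$. A subspace of codimension $1$ contains a fraction $\theta=\frac{q^{\nu-1}-1}{q^\nu-1}$ of $H$. A subspace of codimension $2$ contains a fraction $\theta'=\frac{q^{\nu-2}-1}{q^\nu-1}$. We have $\theta\le1/q$ and $\theta-\theta'\ge(q-1)/q^2\ge1/(2q)$.

The cells are the sets $f=\{b+vw^\top:w\in\F_q^\nu\}$ with $v\in H$. Each has $q^\nu\ge M$ elements and each $b$ lies in $M$ of them, so there are at most $G$ cells. Take orthonormal vectors $e_{h,w}$ for $h\in H$ and $w\in\F_q^\nu$, and put
\[
B_b=\frac1{\sqrt M}\sum_{h\in H}e_{h,\,b^\top h},\qquad
F_f=\frac1{\sqrt M}\sum_{h\in H:\ v^\top h=0}e_{h,\,b^\top h}.
\]
The second definition does not depend on the choice of $b\in f$.

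The product $\ip{B_b}{B_{b'}}$ is the fraction of $h\in H$ with $(b-b')^\top h=0$. For $b\ne b'$ these $h$ lie in a proper subspace, which is a hyperplane if $b-b'$ has rank one. The average over a uniform $b'$ is $q^{-\nu}\le1/M$. This proves the first item.

Let $f$ have direction $v$ and contain $b'$. Then $b\in f$ if and only if $(b-b')^\top h=0$ for all $h$ with $v^\top h=0$. So for $b\notin f$, the indices $h$ at which $B_b$ and $F_f$ agree lie in a subspace of codimension $2$. The same holds for two distinct cells, whether or not their directions are equal. This proves the second item.

Two distinct cells through $b$ have inner product exactly $\theta'$. So their Gram matrix is $(\theta-\theta')I$ plus a positive semidefinite matrix. Finally, each cell has $q^\nu\le qM$ elements. In the incidence graph between groups and cells, split each cell into $q$ vertices of degree at most $M$. By K\H{o}nig's theorem this bipartite graph has a proper edge coloring with $M$ colors. Let $f_b(i)$ be the cell joined to $b$ by color $i$.
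\end{proof}

\subsection{Proof of Lemma~\ref{lem:embed}: Column Selection to Cost}\label{sec:embed}

\noindent\textbf{Bins.} Let $K\ge3G$ be $k$ minus the number of cells. We place each variable $x$ in a \emph{bin} $j(x)\in[K]$ so that:
\begin{itemize}
\item[(B1)] each bin has at most $m$ variables;
\item[(B2)] distinct variables $x,x'$ in one bin satisfy $\ip{B_{b(x)}}{B_{b(x')}}\le1/m$;
\item[(B3)] the variables of a clause lie in distinct bins, and any two bins are both met by at most $D$ clauses.
\end{itemize}
We do this greedily. Call two bins \emph{linked} if some clause has an already placed variable in each. When placing $x$, we avoid three kinds of bins. The first kind are the full bins, of which there are at most $G$. The second kind are the bins that would violate (B2). By the first item of Lemma~\ref{lem:geo}, at most $Gm/M$ groups have inner product above $1/m$ with $b(x)$, so there are at most $Gm^2/M\le G$ such bins. The third kind are the bins holding a variable that shares a clause with $x$, and all bins linked to those. There are $O(m)<G$ of these, so some bin remains. With the third rule, all clauses meeting two given bins contain the variable whose placement first linked them. This gives (B3).

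Since $\theta>1/m$, (B2) has the following consequence. Distinct variables lie in different bins if their groups are equal or share a cell.

\medskip
\noindent\textbf{The dataset.} Take orthonormal vectors $a_j$ for the bins and $e_x$ for the variables, orthogonal to the space of Lemma~\ref{lem:geo}. Let
\[
\alpha^2=\lambda^2\theta+\frac1{4\kappa},\qquad A_j=\alpha a_j .
\]
For a variable $x$ in group $b$, let $y_x$ be the vector in the span of $F_{f_b(1)},\dots,F_{f_b(M)}$ with
\[
\ip{y_x}{F_{f_b(i)}}=-Y_{x,i}/\kappa\qquad\text{for all }i\in[M].
\]
The multiset $P$ has exactly $k$ \emph{anchors} $Z$, each with a multiplicity $W_Z\ge\kappa$:
\begin{itemize}
\item a \emph{bin anchor} $A_j$ of multiplicity $\kappa$ for each bin $j$;
\item a \emph{selector} $\lambda F_f$ of multiplicity $\kappa'=\lceil4(1-\theta)\lambda^2m\kappa\rceil$ for each cell $f$.
\end{itemize}
It also has the following \emph{light} points, each of multiplicity one:
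\begin{itemize}
\item two \emph{literal points} $p_{x,\sigma}=A_{j(x)}+\lambda B_{b(x)}+\sigma(e_x+y_x)$, for $\sigma=\pm1$, for each variable $x$;
\item a \emph{clause point} $\sum_x(A_{j(x)}+\lambda\sigma_xe_x)$ for each clause. The sum is over the variables of the clause, and $\sigma_x$ is the sign of $x$ in it. The literal is true under $u$ if $\sigma_xu_x=1$.
\end{itemize}
The \emph{admissible} anchors of $p_{x,\sigma}$ are $A_{j(x)}$ and the selectors of the cells containing $b(x)$. The admissible anchors of a clause point are the anchors of the bins of its variables. Put
\[
V_0=\sum_{p\text{ light}}(\|p\|^2-\alpha^2),\qquad V=V_0-\frac{N+2\lambda(n_0+|\Psi|)}{\kappa},
\]
where $|\Psi|=O(N)$ is the number of clauses.

\medskip
\noindent\textbf{Inner products.} Let $F_1^*,\dots,F_M^*$ be the basis dual to $F_{f_b(1)},\dots,F_{f_b(M)}$, so that $y_x=-\kappa^{-1}\sum_iY_{x,i}F_i^*$. By the third item of Lemma~\ref{lem:geo}, $\|y_x\|^2\le2qM/\kappa^2\le\lambda^6$. Hence all points have norm $O(1)$. The same item gives $\sum_i\ip{F_i^*}{z}^2\le2q\|z\|^2$ for every vector $z$.

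Let $\eta=1/(100\kappa)$. If $\|z\|\le\lambda$ and $z$ is independent of row $x$, then Hoeffding's inequality gives
\[
\Pr\big[|\ip{y_x}{z}|>\eta\big]\le2\exp\big(-10^{-4}/(4q\lambda^2)\big)\le N^{-4}.
\]
We apply this to every $z=\lambda B_{b'}$ and to every $z=y_{x'}$ with $b(x')\ne b(x)$. Write $\phi_p=\lambda B_{b(x)}+\sigma y_x$ for $p=p_{x,\sigma}$. With probability $0.99$, all literal points $p,p'$ of different groups $b,b'$ satisfy
\begin{equation}\label{eq:phi}
\ip{\phi_p}{\phi_{p'}}=\lambda^2\ip{B_b}{B_{b'}}\pm3\eta .
\end{equation}
We assume this from now on. The rest of the proof is deterministic.

Define the \emph{saving} of a light point $p$ at a location $c$ by
\[
\sv(p,c)=2\ip pc-\|c\|^2-\alpha^2=(\|p\|^2-\alpha^2)-\|p-c\|^2 .
\]
By the second item of Lemma~\ref{lem:geo},
\begin{equation}\label{eq:sv}
\sv(p,Z)\ \begin{cases}
=0&\text{if $Z$ is an admissible bin anchor},\\
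=-\big(\tfrac14+2\lambda\sigma Y_{x,i}\big)/\kappa&\text{if $p=p_{x,\sigma}$ and $Z=\lambda F_{f_{b(x)}(i)}$},\\
\le-\lambda^2/q+2\lambda^4\le-2\lambda^3&\text{if $Z$ is not admissible}.
\end{cases}
\end{equation}
Placing the centers on the anchors shows that $\OPT\le V_0=O(N)$. The next lemma says that no single center can save much, wherever it is placed.

\begin{lemma}[No profitable location]\label{lem:spare}
For every location $c$ and every set $S$ of light points, $\sum_{p\in S}\big(\sv(p,c)+\frac1{8\kappa}\big)\le O(m)$.
\end{lemma}

\begin{proof}
The left side is largest when $c$ is the mean of $S$, and there it equals
\[
\frac1{|S|}\sum_{p,p'\in S}\Big(\ip p{p'}-\alpha^2+\frac1{8\kappa}\Big).
\]
Call $p,p'$ \emph{related} if they have a common admissible bin anchor or are literal points of the same group. Each $p$ is related to $O(m)$ points, and each term is $O(1)$. If $p,p'$ are unrelated, then $\ip p{p'}\le\lambda^2\theta+3\eta\le\alpha^2-\frac1{8\kappa}$ by \eqref{eq:phi} and the first item of Lemma~\ref{lem:geo}. So unrelated pairs contribute nothing positive.
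\end{proof}

\noindent\textbf{From center sets to routings.} A \emph{routing} sends each light point to an admissible anchor or declares it \emph{stray}. If $T_Z$ is the set of points sent to $Z$, the \emph{score} of the routing is
\[
\Phi=\kappa\sum_Z\Bigg(\sum_{p\in T_Z}\sv(p,Z)+\frac{\big\|\sum_{p\in T_Z}(p-Z)\big\|^2}{W_Z+|T_Z|}\Bigg)-\frac{\#\text{strays}}8 .
\]

\begin{lemma}[Cost and score]\label{lem:route}
Every routing without strays has $\Phi\le\kappa(V_0-\OPT)$. Some routing has $\Phi\ge\kappa(V_0-\OPT)$.
\end{lemma}

\begin{proof}
We have $\sv(p,Z+v)=\sv(p,Z)+2\ip{p-Z}v-\|v\|^2$. So the bracket in $\Phi$ equals
\begin{equation}\label{eq:max}
\max_v\Big(\sum_{p\in T_Z}\sv(p,Z+v)-W_Z\|v\|^2\Big).
\end{equation}
Placing a center at the maximizer $Z+v$ for each anchor proves the first claim.

Now take an optimal solution with exactly $k$ centers. Call an anchor \emph{covered} if some center is within distance $\lambda^4$, and call the nearest center \emph{its} center. Distinct anchors are at squared distance at least $\lambda^2/q\ge\lambda^3$, so their centers are distinct. The remaining centers are \emph{spare}, and there are as many of them as uncovered anchors. Send $p$ to $Z$ if $p$ is served by the center of $Z$ and $Z$ is admissible for $p$. Declare all other light points stray.

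The quantity $V_0-\OPT$ is the total saving of the light points minus the cost of the anchors. A covered anchor, together with the points sent to it, contributes at most \eqref{eq:max}. A stray served by the center of a covered anchor has saving at most $-2\lambda^3+O(\lambda^4)\le-\frac1{8\kappa}$, by \eqref{eq:sv}. By Lemma~\ref{lem:spare}, the points served by a spare center contribute at most $-\frac1{8\kappa}$ each, plus $O(m)$ for that center. Each uncovered anchor costs at least $\kappa\lambda^8=m/\lambda$, which pays for one such $O(m)$ term. Hence $V_0-\OPT\le\Phi/\kappa$.
\end{proof}

It remains to evaluate the score. Fix a routing. Let $u_x\in\{-1,0,1\}$ be the sum of $\sigma$ over the points $p_{x,\sigma}$ sent to $A_{j(x)}$. By (B3), a clause point sent to $A_j$ has exactly one variable $x$ in bin $j$. We call $\sigma_xu_x$ its \emph{value}.

\begin{lemma}[Score at the bin anchors]\label{lem:bins}
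The bin anchors contribute
\[
\sum_xu_x^2+2\lambda\sum_{\text{routed clause points}}\text{value}\ \pm\ O(\lambda^2N)
\]
to $\Phi$.
\end{lemma}

\begin{proof}
Fix a bin $j$. For $p\in T_{A_j}$, split $p-A_j$ into its part in the span of $\{e_x:j(x)=j\}$ and an orthogonal remainder. The first parts sum to $\sum_x(u_x+\lambda\gamma_x)e_x$. Here $\gamma_x=O(1)$ is the sum of $\sigma_x$ over the clause points in $T_{A_j}$ that contain $x$. The squared norm of this sum is $\sum_x(u_x^2+2\lambda u_x\gamma_x)+O(\lambda^2m)$.

There are $O(m)$ remainders, each of norm $O(\lambda)$. The remainder of a literal point is $\phi_p$. For different variables these have inner product $O(\lambda^2/m)$, by (B2) and \eqref{eq:phi}. The remainder of a clause point is orthogonal to every $\phi_p$. By (B3) it is also orthogonal to all but $O(1)$ of the other remainders. So the remainders sum to a vector of squared norm $O(\lambda^2m)$.

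Finally, $\kappa/(\kappa+|T_{A_j}|)=1-O(\lambda^9)$, and the savings are zero by \eqref{eq:sv}. Summing over the $K=O(G)$ bins proves the lemma.
\end{proof}

For a selector $Z$, we divide its contribution to $\Phi$ among its points. The \emph{share} of $p\in T_Z$ is
\[
\kappa\sv(p,Z)+\frac{\kappa\sum_{p'\in T_Z}\ip{p-Z}{p'-Z}}{\kappa'+|T_Z|}.
\]

\begin{lemma}[Score at the selectors]\label{lem:sel}
Let $p=p_{x,\sigma}$ be sent to $Z=\lambda F_f$, where $f=f_{b(x)}(i)$. Let $t$ be the number of points of group $b(x)$ in $T_Z$. The share of $p$ is at most
\[
-\frac14+\max\Big\{\frac t{4m},\frac18\Big\}-2\lambda\sigma Y_{x,i}+O(\lambda^2).
\]
If $t=m$ and $|T_Z|\le qm$, then the share is $-2\lambda\sigma Y_{x,i}\pm O(\lambda^2)$.
\end{lemma}

\begin{proof}
Distinct variables represented in $T_Z$ lie in different bins. So for $p'\in T_Z$ with a variable other than $x$, we have $\ip{p-Z}{p'-Z}=\ip{\phi_p-Z}{\phi_{p'}-Z}$. If $p'$ is in the group of $p$, this equals $(1-\theta)\lambda^2\pm O(\lambda^4)$. If $p'$ is in another group, it has absolute value at most $5\eta$. This follows from \eqref{eq:phi}, because both groups lie in $f$ and $\ip{\phi_p}Z,\ip{\phi_{p'}}Z=\lambda^2\theta\pm\eta$. The at most two points of $x$ itself contribute $O(1)\le O(\lambda^4m)$. Therefore
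\[
\kappa\sum_{p'\in T_Z}\ip{p-Z}{p'-Z}=\kappa'\Big(\frac t{4m}\pm O(\lambda^2)\Big)\pm\frac{|T_Z|}{20}.
\]
After division by $\kappa'+|T_Z|$, this is at most a weighted average of $\frac t{4m}+O(\lambda^2)$ and $\frac1{20}$. Together with \eqref{eq:sv}, this gives the first claim. For the second claim, note that $qm/\kappa'=O(\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Suppose first that $u$ and the constant column $i$ have defect zero. Send $p_{x,u_x}$ to its bin anchor, and send $p_{x,-u_x}$ to the selector of $f_{b(x)}(i)$. Send each clause point to the bin of a true literal. Each selector receives $m$ points from each of at most $q$ groups. Lemmas~\ref{lem:bins} and~\ref{lem:sel} give $\Phi\ge N+2\lambda(|\Psi|+n_0)-O(\lambda^2N)$. By Lemma~\ref{lem:route}, $\kappa(\OPT-V)\le O(\lambda^2N)$.

Now take any routing, and fix a group $b$. Let $z_b$ be the number of its variables with $u_x=0$. At most $m+z_b$ of its literal points are not sent to bin anchors. Choose $i_b$ so that the selector of $f_b(i_b)$ receives the most points of the group. Every other selector receives at most $(m+z_b)/2$ of them. We claim that each point $p_{x,\sigma}$ of the group that is not sent to a bin anchor contributes at most
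\begin{equation}\label{eq:share}
\frac{z_b}{4m}-2\lambda\sigma Y_{x,i_b}+O(\lambda^2).
\end{equation}
At the chosen selector, this is Lemma~\ref{lem:sel}. At another selector, the same lemma bounds the share by $-\frac18+\frac{z_b}{8m}+2\lambda+O(\lambda^2)$, which is smaller. A stray contributes $-\frac18$, which is also smaller.

The group has $2m$ points, so the first terms of \eqref{eq:share} sum to at most $z_b/2$. If $u_x\ne0$, then exactly one point of $x$ is counted in \eqref{eq:share}, and it has $\sigma=-u_x$. Let $\bar u$ be $u$ with all zeros replaced by $1$. Adding $\sum_xu_x^2=m-z_b$ from Lemma~\ref{lem:bins}, the group contributes at most
\[
m-\frac{z_b}2+2\lambda\sum_{x:\ b(x)=b}\bar u_xY_{x,i_b}+O(\lambda z_b)+O(\lambda^2m).
\]
Each clause point contributes at most $2\lambda$. If $\bar u$ violates the clause and none of its variables has $u_x=0$, then it contributes at most $-2\lambda$, whether it is routed or stray. At most $D\sum_bz_b$ clauses contain a variable with $u_x=0$. Altogether,
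\[
\Phi\le N+2\lambda(n_0+|\Psi|)-4\lambda\dfc(\bar u,\mathbf i)-\Big(\frac12-O(\lambda)\Big)\sum_bz_b+O(\lambda^2N).
\]
The term with $\sum_bz_b$ is not positive. Applying this bound to the routing from Lemma~\ref{lem:route} gives $\kappa(\OPT-V)\ge4\lambda\min\dfc-O(\lambda^2N)$.
\end{proof}

\subsection{Dependence on the Number of Sites}\label{sec:other}

\begin{proof}[Proof of Theorem~\ref{thm:lower} (the term $sk/\log k$)]
This is the usual reduction from disjointness, as in \cite{CSWZ16}. Each site has a subset of $[k+1]$ and takes its complement as a set of points on a line. The subsets have a common element if and only if $\OPT=0$. An estimate of $\OPT$ decides this directly. Given centers instead, the coordinator picks an element of $[k+1]$ that is not a center and asks every site whether it holds this point, at a cost of $O(s\log k)$ bits. If $\OPT=0$, no site holds it, and otherwise some site does. Lemma~\ref{lem:dj} now gives $\Omega(k)$ using two sites, and $\Omega(sk)$ when $s=\Omega(\log k)$.
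\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} (the term $kd\min\{s,1/\eps\}$)]
Let $s_0=\min\{s,\lfloor1/(100\eps)\rfloor\}$ and $U=s_0k(d-1)$. Each site $l\le s_0$ draws a uniform $\xi_l\in\{\pm1\}^{k(d-1)}$ and cuts it into $k$ points of $\R^{d-1}$. It gives the $j$-th point the extra coordinate $10j\lceil\sqrt U\rceil$. After a shift, the points lie in the grid.

We have $\OPT\le U$, so any solution of cost at most $2U$ has one center for each $j$, which serves exactly the $j$-th points. Let $\Sigma=\sum_l\xi_l$. By \eqref{eq:mean}, a correct output, multiplied by $s_0$, gives a vector $\hat\Sigma$ with $\|\hat\Sigma-\Sigma\|^2\le s_0\eps U\le U/100$.

Let $w$ be a unit vector in the direction of $\hat\Sigma$. On success $\ip w\Sigma\ge\|\Sigma\|-0.2\sqrt U$, and always $\ip w\Sigma\ge-\|\Sigma\|$. Also $\E(\|\Sigma\|-\sqrt U)^2\le\mathrm{Var}(\|\Sigma\|^2)/U\le2s_0\le10^{-4}U$. Hence $\E\ip w\Sigma\ge\sqrt U/6$. Let $\tau$ consist of the transcript and the coins. Since $\tau$ determines $w$, we get $\E\|\E[\Sigma\mid\tau]\|^2\ge U/36$.

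The vectors $\xi_l$ are independent, and they remain independent given $\tau$. So both variances and conditional variances add up, and subtracting them gives
\[
\E\|\E[\Sigma\mid\tau]\|^2=\sum_l\E\|\E[\xi_l\mid\tau]\|^2\le2\ln2\cdot I(\xi_1,\dots,\xi_{s_0};\tau).
\]
The last step applies Pinsker's inequality to each input bit and uses the independence of the bits. The mutual information is at most the length of the transcript, which is therefore $\Omega(U)$.
\end{proof}

\section{Application to Multi-Pass Streaming}

The points now arrive one at a time, and the stream can be read several times. Memory is the number of bits kept between points.

\begin{corollary}[Space bounds for multi-pass streaming]\label{cor:stream}
Two passes and $\tO(k/\eps^3)$ bits suffice to estimate $\OPT$ within $1\pm\eps$. Three passes and $\tO(kd+k/\eps^3)$ bits suffice to find $(1+\eps)$-approximate centers. Under the assumptions of Theorem~\ref{thm:lower}, an algorithm with $t$ passes needs $\Omega(\Lambda/t)$ bits for the first task and $\Omega((kd+\Lambda)/t)$ bits for the second.
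\end{corollary}

\begin{proof}
Project the points to $O(\eps^{-2}\log n)$ dimensions. Every matrix from Lemma~\ref{lem:jl} has a seed of $\tO(1)$ bits. In the first pass, compute a constant-factor solution $A$ while storing $\tO(k)$ points \cite{BMORST11}. In the second pass, let $a(p)$ be the nearest point of $A$ and let $r_p=\dist(p,A)$. Accumulate $R$ and the counts $n_a$, and obtain all samples and probes by weighted reservoir sampling, keeping only the views for a probe. As in Section~\ref{sec:upper}, this yields the estimate and a near-optimal partition. The third pass computes the means of its parts in $\R^d$.

Conversely, two sites can simulate $t$ passes by relaying the memory through the coordinator $O(t)$ times. So Theorem~\ref{thm:lower} with $s=2$ applies.
\end{proof}

\section{Conclusions and Future Work}

For large $k$ and $d$, we have determined up to logarithmic factors the communication needed to approximate Euclidean $k$-means, and the memory needed in a few passes. The accuracy costs $k/\eps^3$ bits, and no amount of interaction lowers the exponent.

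Several questions remain. Our construction needs $k$ to be at least a large power of $1/\eps$, and we do not know the complexity of estimating $\OPT$ below that range. Both of our proofs use the identity \eqref{eq:mean}, so they do not cover $k$-median. Finally, our coordinator searches through $\exp(\tO(k/\eps))$ candidates. It would be interesting to know whether the same communication suffices to match the guarantees of polynomial-time approximation algorithms in polynomial time.

\end{document}
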